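\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tor}{Tor}

\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\colon}
\newcommand{\s}{\mathbf{s}}
\newcommand{\tb}{\mathbf{t}}
\newcommand{\ab}{\mathbf{a}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\spc}{\mathfrak{s}}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\HF}{\mathit{HF}}
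\newcommand{\CF}{\mathit{CF}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\title[Bordered monopole Floer homology]{Bordered monopole Floer homology and a gluing theorem for $\HF^+$ in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We assign a finite-dimensional $A_\infty$ algebra to a closed surface of any genus, and a bimodule to a $3$-dimensional bordism, so that gluing corresponds to the derived tensor product. For a closed $3$-manifold the tensor product computes the full monopole Floer homology, or equivalently $\HF^+$, together with its $U$-action. The module of a $3$-manifold with connected boundary has the same homology as Lipshitz--Ozsv\'ath--Thurston's module $\widehat{\mathit{CFA}}$.
\end{abstract}

\maketitle

\section{Introduction}

Heegaard Floer homology \cite{OS1,OS2} and monopole Floer homology \cite{KM} are isomorphic invariants of closed $3$-manifolds \cite{KLT,CGH}. Each behaves like the $3$-dimensional layer of a $4$-dimensional topological quantum field theory. A basic question is whether this theory extends downward. One wants an algebra for each surface and a module for each $3$-manifold with boundary, such that gluing becomes a tensor product.

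For the version $\widehat{\HF}$, the bordered Floer homology of Lipshitz--Ozsv\'ath--Thurston \cite{LOT} gives such an extension. Much later work aims to enlarge it, including Ozsv\'ath--Szab\'o's Kauffman-states functor \cite{OSKauffman} and Manion's bimodules for singular crossings \cite{Manion}. However, $\widehat{\HF}$ is obtained by setting the variable $U$ to zero, and this variable is needed to define the invariants of closed $4$-manifolds.

For the full theory, gluing theorems are known when the surface is a sphere \cite{OS2,Lin} or a torus (Zemke \cite{Zemke}; see also \cite{LOTMinus}). Programs for higher genus have been announced by Lekili--Perutz in the symplectic setting and by Baldwin--Bloom in the monopole setting, but to our knowledge no gluing theorem has appeared. In this paper we prove one in every genus.

Let $\F=\F_2$. A \emph{bordism} $W\co F_0\to F_1$ is a compact connected oriented $3$-manifold with an identification $\partial W=-F_0\sqcup F_1$, where each $F_i$ is connected or empty. We write $WW'$ for the result of gluing $W$ to $W'\co F_1\to F_2$. A nonempty surface $F$ of genus $g$ comes with a disk $D\subset F$ and with disjoint arcs $d_1,\dots,d_{2g}$ cutting $F^\circ=F\setminus\operatorname{int}D$ into a disk.

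\begin{theorem}\label{thm:main}
There is a finite-dimensional $A_\infty$ algebra $\A(F)$ for each surface $F$, with $\A(\varnothing)=\F$, and an $(\A(F_0),\A(F_1))$-bimodule $M(W)$ for each bordism $W\co F_0\to F_1$, well-defined up to quasi-isomorphism, with the following properties.
\begin{enumerate}
\item If $W$ is closed, $M(W)$ is Kronheimer--Mrowka's complex $\check C(W)$. Otherwise $M(W)$ is finite-dimensional.
\item $M(F\times[0,1])\simeq\A(F)$.
\item For $W\co F_0\to F_1$ and $W'\co F_1\to F_2$ with $F_1\neq\varnothing$, there is a quasi-isomorphism of bimodules
\[
\Pi\co M(W)\,\widetilde\otimes_{\A(F_1)}\,M(W')\to M(WW').
\]
\end{enumerate}
In particular, if a closed $3$-manifold is split as $Y\cup_FN$ along a connected surface, then
\[
\HF^+(Y\cup_FN)\cong\Tor^{\A(F)}(M(Y),M(N)).
\]
\end{theorem}

The variable $U$ does not appear in the algebra. The infinite towers in $\HF^+$ arise because Tor over a finite-dimensional algebra can be infinite-dimensional. In fact our modules are no larger, on homology, than those of the hat theory. For a $g$-element subset $\s$ of $\{1,\dots,2g\}$, let $\Gamma_\s\subset F$ be the boundary of a neighborhood of $D\cup\bigcup_{j\in\s}d_j$.

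\begin{theorem}\label{thm:sutured}
The algebra $\A(F)$ has one distinguished idempotent for each of the $\binom{2g}{g}$ subsets $\s$. For $Y\co\varnothing\to F$, the homology of $M(Y)$ is the sum of sutured Floer homology groups $\bigoplus_\s\mathit{SFH}(Y,\Gamma_\s)$.
\end{theorem}

Zarev \cite{Zarev} showed that this sum is also the homology of $\widehat{\mathit{CFA}}(Y)$. Thus $\HF^+$ is obtained by letting a different algebra act on the same vector spaces. Our next result adds $4$-manifolds with corners. A \emph{cobordism} between $Y,Y'\co\varnothing\to F$ is understood to be a product along $F$.

\begin{theorem}\label{thm:four}
A cobordism $V\co Y\to Y'$ with a set $\mathfrak S$ of spin$^c$ structures induces a module morphism $M(V)\co M(Y)\to M(Y')$. For every $N\co F\to\varnothing$, the map $\Pi$ identifies $M(V)\otimes\id$, up to homotopy, with the monopole map of $V\cup(N\times[0,1])$, summed over the spin$^c$ structures whose restrictions lie in $\mathfrak S$. In particular, $M(Y)$ has an endomorphism which induces $U$ on $\HF^+(Y\cup_FN)$ for every $N$.
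\end{theorem}

\begin{corollary}
If $V$ induces isomorphisms on the $\binom{2g}{g}$ groups of Theorem~\ref{thm:sutured}, then it induces an isomorphism on the monopole Floer homology of $Y\cup_FN$ for every $N$.
\end{corollary}

The natural approach to Theorem~\ref{thm:main} is to form an $A_\infty$ category whose objects are $3$-manifolds bounding $F$, as Baldwin--Bloom proposed. Its compositions involve cobordisms with many ends, all carrying reducible solutions. We avoid this difficulty by using only objects which contain a closed surface on which the spin$^c$ structure is nontorsion, as in Kronheimer--Mrowka's sutured theory \cite{KMSut}. Such objects carry no reducibles, and they see only $U=0$. A version of Auroux's generation argument \cite{Auroux} proves the gluing theorem after a connected sum which has the effect of setting $U=0$. We then realize $U$ as a map in the surgery triangle of the trefoil. It follows that $U$ acts invertibly on the cone of $\Pi$. It also acts locally nilpotently, so the cone is acyclic.

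\subsection*{Further directions}

The operations on $\A(F)$ count solutions of the Seiberg--Witten equations, and we do not give a combinatorial formula for them. It would be very useful to have one. We expect that $\A(F)$ is an extension of the strands algebra of \cite{LOT} by its linear dual. An explicit model could also be compared with the algebras of \cite{OSKauffman,Manion}, in which some $U$ variables are retained.

We do not treat gradings, disconnected surfaces, or self-gluing. We work in characteristic $2$; the triangle of Qiu--Ye \cite{QiuYe} suggests a lift to the integers. One can also ask for an instanton analogue, for which the methods of Tang--Ye \cite{TangYe} seem relevant.

\subsection*{Organization}

Sections~\ref{sec:algebra} and \ref{sec:monopole} contain the algebraic and analytic background. In Section~\ref{sec:def} we define the algebras and bimodules and prove Theorem~\ref{thm:sutured}. Section~\ref{sec:generation} is purely topological. In Section~\ref{sec:gluing} we prove Theorems~\ref{thm:main} and \ref{thm:four}.

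\section{Bordered algebra}\label{sec:algebra}

\begin{convention}
Complexes are ungraded. An $A_\infty$ algebra is an algebra over an idempotent ring $\I=\F^{\times n}$, or equivalently an $A_\infty$ category with $n$ objects. Algebras and modules are unital on homology, as in \cite{Seidel}. Tensor products of algebras and modules are over $\I$.
\end{convention}

For a right module $M$ and a left module $M'$ over $\A$, the derived tensor product is the bar complex
\[
M\,\widetilde\otimes_\A\,M'=\bigoplus_{k\geq0}M\otimes\A^{\otimes k}\otimes M'.
\]
Its differential is the sum of all ways to apply an operation to consecutive factors, and its homology is $\Tor^\A(M,M')$. We will use the following consequence of the spectral sequence of an exhaustive filtration which is bounded below.

\begin{lemma}\label{lem:filter}
Let $Q=\bigoplus_{k\geq1}Q_k$ have differential $\partial_0+\partial_1+\cdots$, where $\partial_i$ lowers $k$ by $i$. If $H(Q,\partial_0)$ is zero, or more generally is acyclic for $\partial_1$, then $Q$ is acyclic.
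\end{lemma}

\section{Kronheimer--Mrowka's complexes}\label{sec:monopole}

\subsection{Definitions}

For a closed connected oriented $3$-manifold $Z$ with a metric and admissible perturbations, write $C(Z)$ for the complex $\check C(Z)$ of \cite{KM}, summed over spin$^c$ structures. Write $\HM(Z)$ for its homology.

\begin{definition}
A \emph{marking} of a $3$-manifold is a closed connected oriented surface $R$ of genus at least $2$ in its interior. A \emph{decoration} is a finite set of markings together with a real $1$-cycle $\eta$. A decorated manifold is \emph{marked} if it has at least one marking.
\end{definition}

On a decorated manifold we use only the spin$^c$ structures with $\langle c_1,R\rangle=2g(R)-2$ for every marking $R$. If $\eta\neq0$, we use the local system $\Gamma_\eta$ of \cite{KMOS} over the fraction field $\K$ of the group ring $\F[\R]$, and we extend scalars to $\K$ elsewhere as needed. Cobordisms then carry a real $2$-chain $\nu$ joining the $1$-cycles at their ends. We keep the notation $C(Z)$ and $\HM(Z)$.

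A marked $Z$ has no reducible critical points. Only finitely many spin$^c$ structures have solutions, and we leave the others unperturbed, so $C(Z)$ is finite-dimensional.

We use the composition law for cobordism maps \cite[Section 26]{KM} and the following facts.
\begin{enumerate}
\item[(M1)] For undecorated $Z$ there is an isomorphism $\HM(Z)\cong\HF^+(Z)$ of $\F[U]$-modules respecting spin$^c$ structures \cite{KLT,CGH}. Every element is killed by a power of $U$.
\item[(M2)] Call a decorated manifold \emph{negligible} if some marking is homologous to a connected surface of smaller, positive genus. If $Z$ is negligible then $\HM(Z)=0$, by the adjunction inequality \cite[Section 40]{KM}.
\item[(M3)] The group $\HM(Z)$ is one-dimensional if $Z=R\times S^1$ is marked by $R$, or if $Z$ is a torus bundle and $\eta$ has intersection number $1$ with the fiber \cite[Sections 2 and 4]{KMSut}.
\end{enumerate}

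\subsection{Families of metrics}

Let $X$ be a connected cobordism from $Z_1\sqcup\dots\sqcup Z_k$ to $Z$, where $Z$ and the $Z_i$ are connected and decorated. Let $K$ be a simple polytope whose facets are labeled by connected separating hypersurfaces of $X$, which are disjoint whenever the facets meet. The markings of $Z$ and of the hypersurfaces are required to be parallel to markings of the $Z_i$.

A \emph{family} over $K$ is a family of metrics and perturbations, fixed on the ends, in which the neck around a hypersurface becomes infinitely long over its facet. We require each facet to be a product $K'\times K''$ carrying the product of families on the two pieces of $X$. A family is \emph{regular} if its parametrized moduli spaces are cut out transversely over every face.

\begin{proposition}\label{prop:family}
If $k>1$, assume that all the $Z_i$ are marked, and that each unmarked hypersurface separates all the $Z_i$ from $Z$. Then a regular family over $\partial K$ extends to a regular family over $K$. Counting solutions gives a map $m_K\co C(Z_1)\otimes\dots\otimes C(Z_k)\to C(Z)$ with
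\begin{equation}\label{eq:boundary}
\partial m_K+m_K\partial=\sum_{K'\times K''}m_{K'}\circ(\id\otimes m_{K''}\otimes\id),
\end{equation}
where the sum runs over the facets.
\end{proposition}

\begin{proof}
For $k=1$ this is the construction of \cite[Section 4]{KMOS} and \cite{Bloom}, which rests on \cite[Sections 24--26]{KM}. The transversality, compactness, finiteness and gluing theorems of \cite[Section 24]{KM} allow any number of ends. Only the bookkeeping of reducibles depends on there being one incoming end; compare \cite[Section 2.5]{KMSut}.

Suppose $k>1$. There are no reducibles on $X$, and $m_K$ counts the isolated solutions whose limit at $Z$ is irreducible or boundary-stable. A broken solution is a tree of solutions on cylinders and on pieces of $X$, rooted at $Z$. A vertex with a marked end is irreducible. Its limit at that end is a nondegenerate irreducible critical point, where gluing is unobstructed. By hypothesis, the vertices without a marked end form a path ending at the root.

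The ends of the one-dimensional moduli spaces are therefore of two kinds. The first are the breakings at $Z$ and at unmarked hypersurfaces. They are exactly those which occur for a cobordism whose single incoming end has no reducible critical points, and they give $\partial m_K$ and the terms for the unmarked hypersurfaces. The second are ordinary breakings at irreducible critical points of marked ends and hypersurfaces. They give the other terms.
\end{proof}

\begin{lemma}\label{lem:sphere}
Allow one further hypersurface, a $3$-sphere cutting off a copy of $\CPb\setminus B^4$ which misses the markings and $\nu$. Give this piece the metric and perturbation of \cite[Section 5]{KMOS}, and sum over all of its spin$^c$ structures. Then \eqref{eq:boundary} holds with no term for the new facet.
\end{lemma}

\begin{proof}
This is the cancellation used in \cite[Section 5]{KMOS} and, for families, in \cite{Bloom}. Each stratum over the new facet is a product, one factor being a moduli space on $\CPb\setminus B^4$. Conjugation acts freely on the spin$^c$ structures of this piece and identifies their moduli spaces. The other factors are unaffected, so the ends cancel in pairs.
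\end{proof}

\subsection{Surgery triads}

A \emph{triad} consists of three Dehn fillings of a torus boundary component of a decorated $3$-manifold, along slopes which meet pairwise once. Its members have a cyclic order $Z,Z',Z''$ in which consecutive members are joined by $2$-handle cobordisms, carrying $\nu=\eta\times[0,1]$.

Suppose these manifolds are closed, and let $f\co C(Z)\to C(Z')$ and $f'\co C(Z')\to C(Z'')$ be the cobordism maps. The composite cobordism contains a sphere as in Lemma~\ref{lem:sphere}. The interval of metrics which stretches $Z'$ at one end and this sphere at the other gives a null-homotopy $h$ of $f'f$.

\begin{theorem}[Kronheimer--Mrowka--Ozsv\'ath--Szab\'o]\label{thm:triangle}
The three cobordism maps form an exact triangle on homology. Moreover, the complex $C(Z)\oplus C(Z')\oplus C(Z'')$ with differential $\partial+f+f'+h$ is acyclic.
\end{theorem}

This is proved in \cite[Section 5]{KMOS}, which includes local coefficients. The second statement is the conclusion of the triangle detection lemma whose hypotheses are verified there; see also \cite{Bloom}. Markings only select a direct summand.

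\section{The algebra and the bimodules}\label{sec:def}

\subsection{Caps}\label{sec:caps}

Let $F$ have genus $g$. Let $R$ be a closed oriented surface of genus $g+2$, let $R^\circ$ be the complement of an open disk in $R$, and put $\Sigma=F^\circ\cup R^\circ$.

\begin{definition}
A \emph{system} $\al$ is a set of $g$ disjoint circles in $\Sigma$ with connected complement. Attach $2$-handles to $\Sigma\times[0,1]$ along $\al\times\{0\}$ and $\partial D\times\{1\}$. The upper boundary is $F\sqcup R$, and the lower boundary is connected of genus $g+2$. Glue the lower boundary to $R$ by an orientation-preserving diffeomorphism $\varphi$. The result is a bordism $Y(\al,\varphi)\co\varnothing\to F$, which we mark by $R$.
\end{definition}

\begin{definition}
A system is \emph{split} if each of its circles either lies in $F^\circ$ or consists of one arc in $F^\circ$ and one arc in $R^\circ$, and if $R^\circ\setminus\al$ is connected. Its \emph{trace} is $\ab=\al\cap F^\circ$.
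\end{definition}

Any $m\leq g$ pairs of points on $\partial R^\circ$ can be joined by disjoint arcs with connected complement. To see this, attach $m$ bands to a collar of $\partial R^\circ$, and fill in the at most $m+1$ new boundary circles with one connected surface. An Euler characteristic count shows that this surface has genus at least $g+2-m\geq2$. By the classification of surfaces, the arcs are unique up to a diffeomorphism of $R^\circ$ fixing the boundary. Hence, for a split system, the collection of bordisms $Y(\al,\varphi)$ as $\varphi$ varies depends only on the isotopy class of the trace.

\begin{definition}
For each $g$-element subset $\s\subset\{1,\dots,2g\}$, fix a split system with trace $\{d_j\}_{j\in\s}$ and a gluing map $\varphi$. Call the resulting bordism $\bar G_\s\co\varnothing\to F$. The \emph{cap} $G_\s\co F\to\varnothing$ is its orientation reverse, marked by the same oriented surface $R$. The empty surface has one cap, the empty manifold.
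\end{definition}

\subsection{Operations}

A \emph{string} is a sequence $(A_0,W_1,A_1,\dots,W_k,A_k)$ in which $A_i$ is a cap for a surface $F_i$, and $F_1,\dots,F_{k-1}$ are nonempty. Each $W_i$ is either a decorated bordism $F_{i-1}\to F_i$, or the symbol $1$, in which case $F_{i-1}=F_i\neq\varnothing$. We only need strings with at most two entries $W_i\neq1$. For $i<j$ put
\[
Z_{ij}=\bar A_iW_{i+1}\cdots W_jA_j,
\]
omitting the symbols $1$.

Take a polygon whose sides are alternately \emph{edges} $e_0,\dots,e_k$ and \emph{ends}. The $i^{th}$ incoming end lies between $e_{i-1}$ and $e_i$, and the outgoing end lies between $e_k$ and $e_0$. Draw disjoint arcs $\ell_1,\dots,\ell_k$ from the incoming ends to the outgoing end. They cut the polygon into regions $\Delta_0,\dots,\Delta_k$ with $e_i\subset\Delta_i$. Then
\[
X=\bigcup_i(\Delta_i\times F_i)\cup\bigcup_i(\ell_i\times W_i)\cup\bigcup_i(e_i\times A_i)
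\]
is a cobordism from $Z_{01}\sqcup\dots\sqcup Z_{k-1,k}$ to $Z_{0k}$. A $1$-cycle $\eta$ in $W_i$ extends to the $2$-chain $\ell_i\times\eta$.

Over a diagonal from $e_i$ to $e_j$ lies a copy of $Z_{ij}$. Cutting along it gives the cobordisms of two shorter strings. The choices made in the polygon form a contractible space, so these identifications can be made compatibly. The diagonals label the facets of an associahedron. For $k>1$, every $Z_{ij}$ other than $Z_{0k}$ contains one of the caps $A_1,\dots,A_{k-1}$ or its reverse, and so is marked.

Proposition~\ref{prop:family} therefore applies. By induction on $k$, choose regular families whose restrictions to facets are products of families already chosen. We obtain maps
\[
\mu_k\co C(Z_{01})\otimes\dots\otimes C(Z_{k-1,k})\to C(Z_{0k}),\qquad k\geq2.
\]
With $\mu_1=\partial$, equation \eqref{eq:boundary} is the $A_\infty$ relation
\begin{equation}\label{eq:Ainf}
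\sum_{i<j}\mu\big(x_1,\dots,x_i,\mu(x_{i+1},\dots,x_j),x_{j+1},\dots,x_k\big)=0.
\end{equation}

\begin{definition}
Let
\[
\A(F)=\bigoplus_{\s,\tb}C(\bar G_\s G_\tb),\qquad M(W)=\bigoplus_{\s,\tb}C(\bar G_\s WG_\tb).
\]
Strings with all $W_i=1$ define the operations on $\A(F)$. Strings containing one bordism $W$ define the bimodule operations on $M(W)$. Strings containing two bordisms $W,W'$ define the components of the bimodule morphism $\Pi$.
\end{definition}

All the required structure relations are cases of \eqref{eq:Ainf}. The leading component of $\Pi$ sends $x\otimes a_1\otimes\dots\otimes a_k\otimes x'$ to $\mu_{k+2}(x,a_1,\dots,a_k,x')$.

The $4$-manifold $G_\s\times[0,1]$ bounds $\bar G_\s G_\s$ and carries no reducibles. Let $e_\s\in\HM(\bar G_\s G_\s)$ be its relative invariant. Gluing it to an incoming end of the cobordism for $\mu_2$ gives a product cobordism. By the composition law, the classes $e_\s$ are units on homology.

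\begin{proposition}\label{prop:invariance}
The quasi-isomorphism types of $\A(F)$ and $M(W)$ do not depend on the metrics, perturbations and families. We have $M(F\times[0,1])\simeq\A(F)$.
\end{proposition}

\begin{proof}
We use the doubling argument of \cite[Section 10]{Seidel}. Given two sets of choices, take two copies of each cap and use one set of choices for each copy. Extend the choices inductively to mixed strings. The two copies of $G_\s$ are isomorphic objects on homology, by the relative invariants of $G_\s\times[0,1]$. So the inclusions of both versions of $\A(F)$ in the doubled category are quasi-equivalences.

To compare two versions of $M(W)$ over fixed algebras, double in the same way, pulling back the choices for the algebras. Each doubled category then has a strict projection to the original, and the two inclusions are sections of it. The two versions of $M(W)$ are restrictions of one bimodule along these sections. Both restriction functors are inverse to pullback by the projection, so the two versions are quasi-isomorphic.

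For $F\times[0,1]$ we may use the same choices as for $\A(F)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sutured}]
Cut $YG_\s$ along $R$. The result is obtained from $Y$ by gluing $R^\circ\times[0,1]$ along an annular neighborhood of $\partial D$, and then attaching $2$-handles along the system $\al$.

Write $R^\circ$ as the union of a collar, $g$ bands along the arcs of $\al$, and a connected surface $S$ of genus at least $2$. The thickened bands are $1$-handles attached to $Y$, and the $2$-handles cancel them. The cancellation changes the suture $\partial D$ to $\Gamma_\s$, both sides of which have Euler characteristic $1-g$. What remains is $S\times[0,1]$, glued along $\Gamma_\s$.

Thus $YG_\s$ is a closure of $(Y,\Gamma_\s)$ in the sense of \cite{KMSut}, and $\HM(YG_\s)$ is by definition its sutured monopole homology. This is isomorphic to $\mathit{SFH}(Y,\Gamma_\s)$ by (M1) and \cite{Lekili}.
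\end{proof}

\subsection{Cobordisms}\label{sec:cob}

Consider strings with $F_0=\varnothing$ and $W_1=Y$. Let $V\co Y\to Y'$ be a cobordism of decorated bordisms, in which each marking of $Y'$ is parallel to a marking of $Y$. We may restrict to any set of spin$^c$ structures on $V$. Replace $\ell_1\times Y$ by $V$ in the cobordism $X$.

A diagonal starting at $e_0$ can now cross $\ell_1$ before or after $V$. Record $V$ by a formal letter $v$ placed in front of the inputs $x_1,\dots,x_k$. The hypersurface $YW_2\cdots W_jA_j$ corresponds to the subword $x_1,\dots,x_j$, and $Y'W_2\cdots W_jA_j$ corresponds to $v,x_1,\dots,x_j$. The hypersurfaces again label the facets of an associahedron. Proposition~\ref{prop:family} gives operations
\[
\mu(v,x_1,\dots,x_k),\qquad k\geq1,
\]
which satisfy \eqref{eq:Ainf} with the rule $\mu(v)=0$. For $k=1$ this is the usual cobordism map. Strings with $W_2=\dots=W_k=1$ define the module morphism $M(V)$.

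Now let $V\co Y\to Y'$ and $V'\co Y'\to Y''$ be consecutive cobordisms in a triad, and insert both along $\ell_1$. We use the word $v',v,x_1,\dots,x_k$. To the subword $v',v$ we assign the sphere in $V\cup V'$ cutting off $\CPb\setminus B^4$. This sphere meets only the hypersurfaces containing $Y'$, that is, those of the subwords $v,x_1,\dots,x_j$. So the polytope is once more an associahedron. By Lemma~\ref{lem:sphere}, we obtain operations
\[
\mu(v',v,x_1,\dots,x_k),\qquad k\geq1,
\]
which satisfy \eqref{eq:Ainf} with the rules $\mu(v)=\mu(v')=\mu(v',v)=0$. For $k=1$ we take the null-homotopy $h$ of Theorem~\ref{thm:triangle}.

\section{Generation by surgery triads}\label{sec:generation}

\begin{definition}
A class $\G$ of diffeomorphism types of decorated bordisms $\varnothing\to F$ is \emph{saturated} if, whenever two members of a triad belong to $\G$, so does the third.
\end{definition}

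Most of our triads come from one move. Let $\alpha$ be a circle in an oriented surface. Let $b$ be an arc which meets $\alpha$ only in its two endpoints, arriving from opposite sides. The graph $\alpha\cup b$ contains two other circles $\alpha'$ and $\alpha''$, which we call the \emph{resolutions} of $\alpha$ along $b$.

A neighborhood of this graph is a punctured torus, in which the three circles meet pairwise once after isotopy. Attaching a $2$-handle along any one of them amounts to attaching a $2$-handle along the boundary of the punctured torus, and then Dehn filling the new torus boundary component. So the three attachments form a triad.

\subsection{Reduction to handlebodies}

A stronger, finite generation version of the next proposition was announced by Baldwin--Bloom. Our proof follows Lickorish's method for simplifying curves \cite{Lickorish}.

\begin{proposition}\label{prop:handlebodies}
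A saturated class which contains all handlebodies bounding $F$ contains all undecorated bordisms $\varnothing\to F$.
\end{proposition}

\begin{proof}
Write a bordism as $H\cup_SB$, where $H$ is a handlebody and $B$ is a compression body from $S$ to $F$. We induct on the genus of $S$. If it equals $g$, the bordism is a handlebody. Otherwise, fix a nonseparating circle $\beta\subset S$ bounding a disk in $B$.

Call a nonseparating circle $\alpha\subset S$ \emph{settled} if $H'\cup B\in\G$ for every handlebody $H'$ bounding $S$ in which $\alpha$ bounds a disk. If both resolutions of $\alpha$ along some arc are settled, then so is $\alpha$. We show by induction on $n=|\alpha\cap\beta|$ that every $\alpha$ is settled.

If $n=1$, the splitting destabilizes, so $\alpha$ is settled. If $n=0$, then $\beta$ either does not separate $S\setminus\alpha$ or separates the two sides of $\alpha$. In both cases there is an arc $b$ as above which crosses $\beta$ once, and both resolutions meet $\beta$ once.

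Let $n\geq2$, and orient $\alpha$. The intersection points divide $\alpha$ into $n$ edges. We claim that some component of $S\setminus(\alpha\cup\beta)$ abuts the left side of one edge and the right side of a different edge. Given the claim, take $b$ in that component. Both resolutions then meet $\beta$ in fewer than $n$ points.

If some arc of $\beta\setminus\alpha$ joins the left side of $\alpha$ to the right side, a component running alongside that arc proves the claim. Otherwise, two components adjacent along an arc of $\beta$ both abut the side of $\alpha$ on which that arc ends. Since $S\setminus\alpha$ is connected, some component abuts both sides of $\alpha$. If the claim fails, this component abuts only one edge $e$. Its boundary then consists of the two sides of $e$ and two arcs of $\beta$, each joining the ends of $e$. These two arcs make up $\beta$. So $\beta$ bounds the closure of the component, which is a contradiction.
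\end{proof}

\subsection{Reduction to the caps}

The next argument is modeled on Auroux's generation theorem for Fukaya categories of symmetric products \cite{Auroux}. We always mark $R\times S^1$ by $R$.

\begin{proposition}\label{prop:caps}
Let $\G$ be a saturated class containing the $\bar G_\s$ and all negligible bordisms. Then $\G$ contains $Y\#(R\times S^1)$ for every undecorated $Y\co\varnothing\to F$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:handlebodies}, we may assume that $Y$ is a handlebody. Then $Y\#(R\times S^1)$ is $Y(\al,\varphi)$ for a system $\al\subset F^\circ$. We will show that $Y(\al,\varphi)\in\G$ for every split system.

Changing $\varphi$ by a Dehn twist along a nonseparating circle $c\subset R$ is $\pm1$-surgery on a push-off of $c$. The third member of this triad is the $0$-surgery. There $R$ compresses along $c$, so it is negligible. Such twists generate the mapping class group, so membership in $\G$ does not depend on $\varphi$. By Section~\ref{sec:caps}, it depends only on the trace $\ab$. It suffices to resolve repeatedly until we reach traces known to give members of $\G$.

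\emph{Step 1: removing circles.} Suppose that a circle $\alpha\in\al$ lies in $F^\circ$. Every component of $F^\circ\setminus\ab$ meets $\partial F^\circ$. So there are disjoint arcs in $F^\circ\setminus\ab$ from the two sides of $\alpha$ to $\partial F^\circ$. Join their ends by a nonseparating arc in $R^\circ\setminus\al$, which exists because that surface is connected and has positive genus. The two resolutions along the resulting arc are split systems with fewer circles in $F^\circ$. We may therefore assume that $\ab$ consists of $g$ arcs.

\emph{Step 2: splitting an arc.} Let $a\in\ab$ be the trace of $\alpha$. Let $b_0$ be an arc from an interior point of $a$ to $\partial F^\circ$, otherwise disjoint from $\ab$. Continue $b_0$ by a nonseparating arc in $R^\circ\setminus\al$ which ends on the other side of $\alpha$. Both resolutions are split systems. Their traces are obtained by replacing $a$ with the union of $b_0$ and one half of $a$. We call this \emph{splitting $a$ along $b_0$}.

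If $\ab$ meets some $d_j$, split along the segment of $d_j$ from an endpoint to the nearest intersection point. After a small isotopy, both new traces have fewer intersections with $d_1\cup\dots\cup d_{2g}$. So we may assume that $\ab$ lies in the disk obtained by cutting $F^\circ$ along the $d_j$. The boundary of this disk alternates between $4g$ copies of the $d_j$, which we call \emph{sides}, and $4g$ segments of $\partial F^\circ$.

\emph{Step 3: shortening the arcs.} Call an arc \emph{short} if it cuts off a subdisk containing at most one side. If some arc is not short, choose such an arc $a$ cutting off a subdisk $E$ in which all other arcs are short. Let $m\geq2$ be the number of sides in $E$.

No short arc in $E$ cuts off two sides of $E$. Hence $a$ can be joined, in the complement of $\ab$, to the segment of $\partial F^\circ$ between two consecutive sides of $E$. Splitting replaces $a$ by an arc whose corresponding subdisk has fewer than $m$ sides and contains only short arcs. By induction on $m$, and then on the number of arcs which are not short, we may assume that all arcs are short.

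\emph{Step 4: short arcs.} Each arc is now boundary-parallel in $F^\circ$ or parallel to some $d_j$. If one is boundary-parallel, its circle is isotopic in $\Sigma$ to a circle $c\subset R^\circ$. If none is, but two are parallel to the same $d_j$, take two adjacent ones. The band sum of their circles across the rectangle between them is isotopic to a circle $c\subset R^\circ$.

In both cases $c$ is homologically nontrivial and bounds a disk on the $\al$ side. So $R$ compresses along a nonseparating circle, and the bordism is negligible. In the remaining case $\ab$ is isotopic to $\{d_j\}_{j\in\s}$ for some $\s$, which is the trace for $\bar G_\s$.
\end{proof}

\section{Checking the gluing theorem}\label{sec:gluing}

\subsection{The cone of the gluing map}

Fix a bordism $N\co F\to\varnothing$, possibly with markings but with no $1$-cycle. For a decorated $Y\co\varnothing\to F$, let
\[
Q(Y)=C(YN)\oplus\bigoplus_{k\geq0}M(Y)\otimes\A(F)^{\otimes k}\otimes M(N)
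\]
be the cone of $\Pi$. Its differential is the sum of all ways to apply $\mu$ to consecutive factors. We filter it by the number of factors, as in Lemma~\ref{lem:filter}. The first factor always lies in $C(YN')$, where $N'$ is $N$ or one of the caps.

A cobordism $V\co Y\to Y'$ gives a map
\[
Q(V)(x_1\otimes\dots\otimes x_k)=\sum_{j\geq1}\mu(v,x_1,\dots,x_j)\otimes x_{j+1}\otimes\dots\otimes x_k,
\]
which is a chain map by Section~\ref{sec:cob}. The part preserving the number of factors is the cobordism map $C(YN')\to C(Y'N')$, tensored with the identity. Applying Lemma~\ref{lem:filter} to the cone of $Q(V)$ gives the following.

\begin{lemma}\label{lem:equiv}
If $V$ induces an isomorphism $\HM(YN')\to\HM(Y'N')$ for every such $N'$, then $Q(V)$ is a quasi-isomorphism.
\end{lemma}

\begin{definition}
A decorated bordism $Y$ is \emph{good} if $Q(Y)$ is acyclic.
\end{definition}

By Lemma~\ref{lem:equiv} for a product cobordism, goodness does not depend on the analytic choices made for $Y$.

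\begin{lemma}\label{lem:triad}
The good bordisms form a saturated class. If $Y,Y',Y''$ is a triad in cyclic order and $Y$ is good, then $Q(Y')\to Q(Y'')$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The map $\sum_j\mu(v',v,x_1,\dots,x_j)\otimes x_{j+1}\otimes\dots\otimes x_k$ is a null-homotopy of $Q(V')Q(V)$. Together with $Q(V)$ and $Q(V')$, it makes $Q(Y)\oplus Q(Y')\oplus Q(Y'')$ into a complex.

For the part $\partial_0$ of the differential, this complex is a direct sum of tensor products. The first factor of each is the complex of Theorem~\ref{thm:triangle} for a triad $YN',Y'N',Y''N'$. So the total complex is acyclic by Lemma~\ref{lem:filter}, and both statements follow.
\end{proof}

\begin{proposition}\label{prop:marked}
For every undecorated $Y$, the bordism $Y\#(R\times S^1)$ is good.
\end{proposition}

\begin{proof}
Negligible bordisms are good by (M2) and Lemma~\ref{lem:filter}.

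For $\bar G_\s$, use the choices already made for strings beginning with $G_\s,1$. Then $H(Q(\bar G_\s),\partial_0)$, with the differential $\partial_1$, is the $\s$-summand of the augmented bar complex of the module $H_*M(N)$ over the algebra $H_*\A(F)$. The map $x\mapsto e_\s\otimes x$ contracts it. So $\bar G_\s$ is good by Lemma~\ref{lem:filter}.

Now apply Lemma~\ref{lem:triad} and Proposition~\ref{prop:caps}.
\end{proof}

\subsection{Passing to a torus bundle}

Let $T$ and $P$ be the results of $0$-surgery and $(-1)$-surgery on the left-handed trefoil. Then $T$ is a torus bundle, $P$ is the Poincar\'e sphere, and $T,S^3,P$ is a triad in cyclic order. Decorate this triad by a meridian $\eta$ in the knot complement. In $T$ it meets the fiber once.

\begin{lemma}\label{lem:V}
There is a cobordism $V\co R\times S^1\to T$, with a $2$-chain $\nu$ bounding $\eta$, which induces an isomorphism on $\HM$ over $\K$.
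\end{lemma}

\begin{proof}
By (M3), it is enough to find a nonzero map.

Let $c\subset R$ and $c'\subset T^2$ be nonseparating circles. The torus $c\times c'\subset R\times T^2$ is Lagrangian, homologically essential, and disjoint from a copy of $R$. Following Gompf \cite{Gompf}, perturb the symplectic form to make this torus symplectic, and form the sum along it with an elliptic K3 surface which has a cusp fiber.

The result is a closed symplectic manifold $(X_0,\omega)$ with $b^+>1$. It contains disjoint copies of $R\times D^2$ and of a cusp neighborhood. The latter is the trace of $0$-surgery on the right-handed trefoil \cite{GS}. So the complement of the two pieces is a cobordism $V\co R\times S^1\to T$.

Let $\kappa$ be the canonical class and let $\tau$ be the class of an elliptic fiber. We have $\kappa\cdot R=2g(R)-2\neq0$, $\kappa\cdot\tau=0$ and $\omega\cdot\tau>0$. Hence $R$ and $\tau$ are linearly independent. Choose a real $2$-cycle $\nu$ with $\nu\cdot R=0$ and $\nu\cdot\tau=1$. Choose it generically, so that an integral cohomology class vanishes on $\nu$ only if it is a real multiple of the Poincar\'e dual $R^*$ of $R$. We can arrange that $\nu$ misses $R\times D^2$ and meets $T$ in $\eta$, suitably oriented. Consider
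\begin{equation}\label{eq:SW}
\sum_\spc\mathit{SW}(X_0,\spc)\,t^{\langle c_1(\spc),\nu\rangle}\in\K,
\end{equation}
summed over the $\spc$ with $c_1(\spc)\cdot R=2g(R)-2$ and $c_1(\spc)^2=\kappa^2$. The last condition says that the moduli space has dimension zero.

By Taubes \cite{Taubes1,Taubes2}, there is a spin$^c$ structure $\spc_0$ with $c_1=\kappa$ and odd invariant, and every other $\spc$ with nonzero invariant has $c_1(\spc)\cdot\omega<\kappa\cdot\omega$. A term of \eqref{eq:SW} with the same exponent as $\spc_0$ has $c_1=\kappa+\lambda R^*$ over $\R$. The equation $c_1^2=\kappa^2$ forces $\lambda=0$. So nothing cancels the term of $\spc_0$, and \eqref{eq:SW} is nonzero.

There are no reducibles on $X_0\setminus B^4$ in these spin$^c$ structures. Thus \eqref{eq:SW} is the coefficient of the lowest generator of $\HM(S^3)$ in the relative invariant of $X_0\setminus B^4$ \cite[Section 27]{KM}. By the composition law, this relative invariant is obtained from that of $R\times D^2$ by applying the map of $V$, followed by the map of the punctured cusp neighborhood. So the map of $V$ is nonzero.
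\end{proof}

For a connected $3$-manifold $Z$, remove from $V$ a neighborhood of an arc which joins its ends and misses $\nu$ and $R$. Glue in $(Z\setminus B^3)\times[0,1]$. This gives a cobordism $V_Z\co Z\#(R\times S^1)\to Z\#T$.

\begin{proposition}\label{prop:torus}
For every closed undecorated $Z$, the cobordism $V_Z$ induces an isomorphism on $\HM$. For every undecorated $Y\co\varnothing\to F$, the bordism $Y\#T$ is good.
\end{proposition}

\begin{proof}
The maps of the cobordisms $V_Z$ commute with the maps in the exact triangle of any triad supported in $Z\setminus B^3$. By the five lemma, the manifolds $Z\setminus B^3$ for which the map is an isomorphism form a saturated class of bordisms $\varnothing\to S^2$. This class contains the ball by Lemma~\ref{lem:V}. The first statement now follows from Proposition~\ref{prop:handlebodies}.

The first statement remains true when $Z$ has markings, since they select a direct summand. Apply it to $Z=YN'$. By Lemma~\ref{lem:equiv}, $Q(V_Y)$ is a quasi-isomorphism. So $Y\#T$ is good by Proposition~\ref{prop:marked}.
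\end{proof}

\subsection{Removing the connected summand}

The cycle $\eta$ bounds in $S^3$ and in $P$. A choice of bounding chains trivializes the local systems there, by rescaling generators, and we suppress them. The middle cobordism of the triad gives a $U$-equivariant map
\[
f_Z\co\HM(Z)\to\HM(Z\#P)
\]
over $\K$, for every closed $Z$.

\begin{lemma}\label{lem:kerU}
The kernel of $f_Z$ equals the kernel of $U$.
\end{lemma}

\begin{proof}
It suffices to treat undecorated $Z$. We use (M1) and the connected sum formula \cite[Theorem 6.2]{OS2}, in the form
\[
\CF^+(Z\#Z')\simeq\CF^-(Z)\otimes_{\F[U]}\CF^+(Z').
\]
Since $P$ is an L-space, $\HM(Z\#P)\cong\HM(Z)$ as $\K[U]$-modules.

By (M3), the marked summand of $\CF^+(R\times S^1)$ is quasi-isomorphic to $\F[U]/U$. Together with Proposition~\ref{prop:torus}, this shows that $U$ acts by zero on $E=\HM(Z\#T)$, and that
\[
\dim E=\dim\widehat{\HF}(Z)=\dim\ker U+\dim\coker U.
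\]
Here the kernel and cokernel are taken on $\HM(Z)$.

The exact triangle gives a short exact sequence of $\K[U]$-modules
\[
0\to\coker f_Z\to E\to\ker f_Z\to0.
\]
So $U$ kills both $\ker f_Z$ and $\coker f_Z$. It follows that $\ker f_Z\subset\ker U$ and $\dim\coker f_Z\leq\dim\coker U$. The dimensions of $\ker f_Z$ and $\coker f_Z$ add up to $\dim E$, so the inclusion is an equality.
\end{proof}

\begin{proposition}\label{prop:good}
Every undecorated bordism $Y\co\varnothing\to F$ is good.
\end{proposition}

\begin{proof}
We may work over $\K$. Let $Y_n$ be the connected sum of $Y$ with $n$ copies of $P$. Then $Y_n\#T,\,Y_n,\,Y_{n+1}$ is a triad, and its first member is good by Proposition~\ref{prop:torus}. By Lemma~\ref{lem:triad}, all the maps
\[
Q(Y_0)\to Q(Y_1)\to Q(Y_2)\to\cdots
\]
are quasi-isomorphisms. So $Q(Y)$ has the same homology as the direct limit $Q_\infty$.

These maps respect the filtration by the number of factors. The graded pieces of $Q_\infty$ are sums of tensor products whose first factor is $\varinjlim C(Y_nN')$. The homology of this factor is the direct limit of the groups $\HM(Y_nN')$ under the maps $f_{Y_nN'}$.

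Let $x\in\HM(Y_nN')$. By (M1), we have $U^mx=0$ for some $m\geq1$. Then $U^{m-1}x\in\ker U$, so Lemma~\ref{lem:kerU} gives $U^{m-1}f_{Y_nN'}(x)=0$. By induction, $x$ maps to zero after $m$ steps. Hence the direct limit of the homology groups vanishes. The filtration of $Q_\infty$ is exhaustive and bounded below, and its graded pieces are acyclic, so $Q_\infty$ is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) holds by construction. Part (2) and well-definedness are Proposition~\ref{prop:invariance}.

For (3), fix caps $G_\s$ for $F_0$ and $G_\tb$ for $F_2$. The corresponding summand of the cone of the leading component of $\Pi$ is $Q(Y)$, where $Y=\bar G_\s W$ and $N=W'G_\tb$. If $F_0$ is empty, it is acyclic by Proposition~\ref{prop:good}.

Otherwise, forget the marking $R$ of $Y$. The resulting bordism is good. Its complex $Q$ splits according to the value of $\langle c_1,R\rangle$, and one summand is the complex of the marked bordism. So $Y$ is good, and $\Pi$ is a quasi-isomorphism. The last statement of the theorem follows from (M1).
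\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
The morphism $M(V)$ was defined in Section~\ref{sec:cob} without reference to $N$. The chain map $Q(V)$ between the two cones has three components. They are $M(V)\otimes\id$, the cobordism map $C(YN)\to C(Y'N)$, and a map from the bar complex to $C(Y'N)$. The last is the required homotopy.

For the final statement, take $V=(Y\times[0,1])\#\CPb$. Let $\mathfrak S$ consist of the spin$^c$ structures whose first Chern class evaluates to $3$ on the exceptional sphere. By the blow-up formula \cite[Section 39]{KM}, the induced map on $\HM(YN)$ is $U$.
\end{proof}

\end{document}
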